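\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Expanders of Every Genus]{Expanders of Every Genus for Mean Curvature Flow}
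\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cone in $\RR^3$ that has three or more sheets and lies close enough to a plane is the asymptotic cone of connected, embedded expanders of every genus. No symmetry is assumed, and each genus occurs at least twice. The statement is false for cones with fewer than three sheets. It follows that there is a singularity of mean curvature flow from which the surface can emerge with any prescribed genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ilmanen conjectured in 1995 that a surface moving by mean curvature in $\RR^3$ loses genus at every singularity other than a neckpinch or a shrinking sphere \cite{ilmanen}. Hoffman, Mart\'in, and White \cite{HMW} recently disproved the conjecture: they found highly symmetric singularities at which the genus can go up by an arbitrarily large amount. We show here that \emph{every} genus can come out of those singularities, and that the phenomenon does not depend on symmetry.

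A surface $E$ is an {\bf expander} if $t^{1/2}E$, $t>0$, moves by mean curvature, and a surface $M$ is a {\bf shrinker} if $|t|^{1/2}M$, $t<0$, does. When $M$ and $E$ are smoothly asymptotic to the same cone, the two flows join to form a flow with a single singular point. So the question is which expanders are asymptotic to a given cone.

Write $r=(x^2+y^2)^{1/2}$. We call a cone $C$ {\bf $m$-sheeted and $\eps$-flat} if its intersection with the unit sphere lies in $\{|z|<\eps r\}$ and consists of $m$ disjoint, smooth, simple closed curves, each winding once around the $z$-axis. The result of Hoffman, Mart\'in, and White concerns the group $G_k$, of order $4k$, of symmetries of a Costa--Hoffman--Meeks surface.

\begin{theorem}[{\cite[Theorem 5.1]{HMW}}]\label{old-theorem}
If $\eps$ is small enough, then for every odd prime $p$ and every $n\ge0$, each $3$-sheeted, $\eps$-flat, $G_k$-invariant cone has at least four $G_k$-invariant expanders of genus $p^nk-1$ smoothly asymptotic to it.
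\end{theorem}

We prove:

\begin{theorem}\label{intro-theorem}
For each $m\ge3$ there is an $\eps=\eps(m)>0$ with the following property. Let $C$ be any $m$-sheeted, $\eps$-flat cone, and let $g\ge0$ be any integer. Then there are at least two non-congruent, connected, properly embedded expanders of genus $g$ that are smoothly asymptotic to $C$.
\end{theorem}

Thus the symmetry hypothesis, the arithmetic condition on the genus, and the restriction to three sheets can all be dropped. As in \cite{HMW}, the curves may be arbitrarily long and need not be graphs over the equator. The number $\eps$ depends neither on the curves nor on $g$.

The condition $m\ge 3$ is sharp. The only expander asymptotic to a plane is that plane. By a theorem of L.~Chen \cite[Corollary 1.2]{lchen}, every expander asymptotic to a rotationally symmetric double cone is rotationally symmetric, and so has genus $0$.

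Theorem~\ref{intro-theorem} does not contain Theorem~\ref{old-theorem}. When $C$ happens to be symmetric we do not claim that our expanders are, and we obtain two of them rather than four. We also do not determine the best value of $\eps(m)$.

Applied to the cones of the shrinkers in \cite{HMW-shrinkers}, Theorem~\ref{intro-theorem} gives a shrinker that can be continued through its singularity with any genus we choose. A gluing theorem of J.~Chen \cite{jchen} transfers this to flows of closed surfaces. See Section~\ref{ilmanen-section}.

\bigskip

Expanders are the critical points of the weighted area $\int e^{|p|^2/4}$. Following \cite{HMW}, we first find expanders with boundary in a large sphere and then let the radius grow. The method used in the ball, however, is different. The proof of Theorem~\ref{old-theorem} computes a mapping degree, and without symmetry one expects that degree to vanish. Indeed, if $C$ is rotationally symmetric, expanders of positive genus come in circles, and a circle has Euler characteristic $0$. We use min-max theory instead. There are three main points.

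First, we need a family of surfaces that cannot lose all of its top-genus members. A surface $\Sigma$ of genus $g$ with $m$ boundary curves has first Betti number $b=2g+m-1$. When $m\ge3$, we arrange $b$ necks on $\Sigma$ whose waists form a basis of homology. This gives a simplex of surfaces in which the $i$th waist is pinched to a point on the $i$th face. To each member of any such family we assign, continuously, a real cohomology class that vanishes on every pinched loop. This defines a map of degree one of the simplex, so some member is assigned a class whose periods are linearly independent over $\QQ$. On that member no homologically nontrivial loop is pinched. We take the min-max of the area over the unpinched members only.

Second, the min-max surface might have lower genus. In that case all nearby surfaces have short nontrivial loops. We pinch those loops, which lowers the min-max value, a contradiction.

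Third, we must keep the family from falling apart into $m$ separate sheets. To do so we add to the area a penalty for having $m$ sheets near the origin. When the cone is flat enough, the penalty turns out to be locally constant at the min-max surface, so that surface is a true expander.

\bigskip

Nonuniqueness of expanders goes back to Angenent, Chopp, and Ilmanen \cite{ACI}. Bernstein and Wang developed a mountain-pass theorem and a degree theory for them \cite{bw-pass,bw-degree}. Shao and Zou \cite{sz} gave the first examples of positive genus, including a rotationally symmetric cone with expanders of arbitrarily large genus. Mramor and Wang \cite{mramor-wang} recently constructed stable, knotted expanders of any positive genus, for cones with many ends that are designed to suit the desired surface. To our knowledge, no cone was previously known to have expanders of every genus.

Several ideas below come from earlier work. The distinction between big and small surfaces is from \cite{HMW}, and we use a theorem of that paper to let the radius tend to infinity. The strategy of prescribing the genus in Simon--Smith theory, by pinching the surfaces near a min-max surface of low genus, is due to Chu and Li \cite{chu-li} and Chu, Li, and Wang \cite{clw}. Chu \cite{chu} used it, with a family of surfaces built from trigonometric polynomials, to find minimal surfaces of every genus in $3$-spheres of positive Ricci curvature. Our necklace of necks is a relative of his family. Those theorems concern closed manifolds of positive Ricci curvature and do not apply here, so we prove what we need. For min-max theory with fixed boundary but no control of genus, see De Lellis and Ramic \cite{dr}.

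\bigskip

Section~\ref{prelim-section} lists the results we quote. Sections~\ref{critical-section} and~\ref{big-small-section} study the varifolds that can arise from min-max, and Section~\ref{main-section} states the main theorem in full. Section~\ref{pinched-section} contains the topological argument. Sections~\ref{near-section} and~\ref{deform-section} supply the deformations, which are put together in Section~\ref{proof-section}. Section~\ref{ilmanen-section} gives the application to flows.

\section{Preliminaries}\label{prelim-section}

Let $B(p,s)$ denote an open ball, and let $B=\overline{B(0,R)}$. Varifolds are two-dimensional and need not be rectifiable. We identify a surface with its multiplicity-one varifold, and $\dist$ denotes a metric for weak convergence of varifolds of bounded mass. Put
\[
w(p)=e^{|p|^2/4},\qquad A(V)=\int w\,d\|V\|.
\]
Thus $A$ is area in the metric $w\,\delta_{ij}$, whose minimal surfaces are the expanders.

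Let $\Gamma$ be a finite union of disjoint, smooth, simple closed curves in $\partial B$. A surface {\bf spans} $\Gamma$ if it is compact, smoothly embedded in $B$, transverse to $\partial B$, and meets $\partial B$ exactly in its boundary $\Gamma$. The genus of a disconnected surface is the sum of the genera of its components.

On an expander, $\Delta|p|^2=4+|p^\perp|^2$. Hence there are no closed expanders, and any expander $S$ spanning $\Gamma$ satisfies
\begin{equation}\label{area-bound}
A(S)\le \tfrac12Re^{R^2/4}\length(\Gamma).
\end{equation}

A surface $M$ is {\bf $\eta$-almost minimizing} ($\eta$-a.m.) in an open set $U$ if there is no isotopy $\psi_t$, $0\le t\le1$, supported in $U$ and starting at the identity, such that
\[
A(\psi_tM)\le A(M)+\eta/8\ \text{ for all $t$},\qquad A(\psi_1M)\le A(M)-\eta .
\]
An {\bf annulus} is a set $\{q:s<|q-p|<t\}$ with $0<s<t$.

Besides Allard's compactness and regularity theorems \cite{allard1,allard2}, we use the following three results.

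\begin{theorem}[Simon--Smith; see {\cite[Proposition 6.3 and Theorem 7.1]{cd}}]\label{ss-theorem}
Let $M_j$ be smooth, properly embedded surfaces in an open set $U$ that converge to a varifold $V$ stationary for $A$ in $U$, and let $\eta_j\to0$. Suppose that each $p\in U$ has an $s(p)>0$ such that, in each annulus with center $p$ and outer radius less than $s(p)$, the surface $M_j$ is $\eta_j$-a.m.\ for all large $j$. Then $V$ is a smooth embedded expander in $U$, with integer multiplicities.
\end{theorem}

(The proof in \cite{cd} is local.)

\begin{theorem}[White]\label{white-theorem}
\
\begin{enumerate}
\item A sequence of properly embedded expanders in an open set, with locally bounded area and genus, has a subsequence converging as varifolds to a smooth embedded expander with integer multiplicities \cite{white18}.
\item Call $\Gamma$ {\bf bumpy} if no expander spanning $\Gamma$ has a nonzero Jacobi field vanishing on $\Gamma$. Bumpy curves in $\partial B$ are dense in the smooth topology \cite{white87}; see also \cite[\S2]{hoffman-white}.
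\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorems 12.4 and 12.6]{HMW}}]\label{escape-theorem}
Let $C$ be a cone that is smooth away from the origin. There is an $\tilde R$ such that if $R>\tilde R$ and $E$ is an expander spanning $C\cap\partial B(0,R)$, then $E\setminus B(0,\tilde R)$ is a normal graph over part of $C$, and its tangent planes make angles less than $\pi/4$ with the radial direction. Any sequence of such expanders with fixed genus and with $R\to\infty$ has a subsequence converging smoothly, with multiplicity one, to a properly embedded expander smoothly asymptotic to $C$.
\end{theorem}

\section{Critical Varifolds}\label{critical-section}

Let $C$ be an $m$-sheeted, $\eps$-flat cone with $\eps\le1/4$. Let $d:\RR^3\setminus\{0\}\to[0,1]$ be a dilation-invariant function that equals the angular distance to $C$ near $C$, and is smooth and positive off $C$. Choose $N\ge10$ so that $|D^2d|\le\frac14N|p|^{-2}$ off $C$. We choose $N$ so that it also serves for all cones smoothly close to $C$. From now on,
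\begin{equation}\label{R-large}
R\ge10,\qquad R^2\ge2N,\qquad \Gamma=C\cap\partial B.
\end{equation}

Fix a smooth, nonincreasing function $\phi=\phi(r)$ that equals $1$ for $r\le1$, is positive for $r<2$, and vanishes for $r\ge2$. A vectorfield $X$ on $B$ is {\bf inward} if $X\cdot p\le0$ on $\partial B$, and {\bf strictly inward} if the inequality is strict.

\begin{definition}
Let $\lambda\ge0$ and $\rho=(1+\lambda\phi)w$. A varifold $V$ in $B$ is {\bf $\lambda$-critical} if
\begin{equation}\label{critical}
\int(\rho\Div_TX+X\cdot\nabla\rho)\,dV(p,T)+\int_\Gamma w|X|\,d\Hh^1\ge0
\end{equation}
for every smooth inward vectorfield $X$.
\end{definition}

Such a varifold is stationary for the weight $\rho$ in the interior of $B$. Every expander spanning $\Gamma$ is $0$-critical.

\begin{lemma}\label{barrier-lemma}
If $V$ is $\lambda$-critical, then
\begin{enumerate}
\item $|z|\le\eps(r^2+4)^{1/2}$ on $\spt V$;
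\item $d\le N(|p|^{-2}-R^{-2})$ on $\spt V\setminus\{0\}$;
\item $\|V\|(\partial B)=0$, and $\|V\|$ has no atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $u\le0$ on $\Gamma$, that $u$ is smooth and $p\cdot\nabla u\ge0$ where $u>0$, and that
\begin{equation}\label{subsolution}
\tr_TD^2u+\nabla u\cdot\nabla\log\rho>0
\end{equation}
for all planes $T$ at all points of $\{u>0\}\cap\spt V$. Then $u\le0$ on $\spt V$. To see this, put $X=-\chi(u)\nabla u$ in \eqref{critical}, where $\chi$ is nondecreasing and vanishes exactly on $(-\infty,t]$, and $t>0$ is arbitrary.

For (1), take $u=\pm z-\eps(r^2+4)^{1/2}$. Then
\[
\tr_TD^2u\ge-\frac{2\eps}{(r^2+4)^{1/2}},\qquad
p\cdot\nabla u=u+\frac{4\eps}{(r^2+4)^{1/2}},\qquad
\nabla u\cdot\nabla\phi\ge0.
\]
Since $\nabla\log w=p/2$, the left side of \eqref{subsolution} is at least $u/2$.

For (2), take $u=d-N(|p|^{-2}-R^{-2})$. This is negative where $|p|\le3$. By (1), $r>2$ on the rest of $\spt V$, so $\rho=w$ there. Since $p\cdot\nabla u=2N|p|^{-2}$, the left side of \eqref{subsolution} is at least
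\[
-\tfrac12N|p|^{-2}-4N|p|^{-4}+N|p|^{-2}>0\qquad(|p|\ge3).
\]

By (2), $\spt V\cap\partial B\subset\Gamma$. Let $\pi$ be the nearest point projection to $\Gamma$, and let $\chi\ge0$ be a cutoff equal to $1$ near $0$. The field $-\chi(|p-\pi(p)|/s)(p-\pi(p))$ is inward and vanishes on $\Gamma$. Using it in \eqref{critical} and letting $s\to0$ gives $\|V\|(\Gamma)=0$. The same argument with an interior point in place of $\Gamma$ shows that there are no atoms.
\end{proof}

\begin{lemma}\label{boundary-lemma}
Let $V$ be $0$-critical, and suppose that in the interior of $B$ it is a smooth embedded surface with integer multiplicities. Suppose also that $V$ is a limit of surfaces spanning curves that converge smoothly to $\Gamma$. Then $V$ is an expander spanning $\Gamma$, with multiplicity one.
\end{lemma}

\begin{proof}
By Lemma~\ref{barrier-lemma}, $V$ is an integral varifold with no mass on $\Gamma$ and with bounded mean curvature in $\RR^3\setminus\Gamma$. So it has a tangent cone at each $q\in\Gamma$, by Allard's boundary monotonicity formula. Every small circle linking $\Gamma$ meets the approximating surfaces. This gives a quadratic lower bound for area, so the cone is nonzero.

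Let $e=-q/R$, and let $\nu$ be the unit normal to $C$ at $q$. By Lemma~\ref{barrier-lemma}(2) and \eqref{R-large}, the tangent cone lies in the wedge $\{v:|v\cdot\nu|\le v\cdot e\}$. Hence it is a finite sum of halfplanes bounded by the tangent line to $\Gamma$ \cite[\S5]{allard2}. List them with multiplicity, and let $\nu_i$ be their inward unit conormals. Then $e\cdot\nu_i\ge1/\sqrt2$. On the other hand, using $X=\chi(|p-q|/s)e$ in \eqref{critical}, dividing by $s$, and letting $s\to0$ gives $\sum e\cdot\nu_i\le1$. So there is just one halfplane.

By Allard's boundary regularity theorem, $V$ is smooth and has multiplicity one near $\Gamma$. Since there are no closed expanders, every component of $\spt V$ reaches $\Gamma$.
\end{proof}

\begin{corollary}\label{compactness-corollary}
Let $S_i$ be expanders of bounded genus spanning curves that converge smoothly to $\Gamma$. Then a subsequence converges smoothly, up to the boundary and with multiplicity one, to an expander spanning $\Gamma$. In particular, a bumpy $\Gamma$ is spanned by only finitely many expanders of genus at most $g$.
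\end{corollary}

\begin{proof}
By \eqref{area-bound} and Theorem~\ref{white-theorem}(1), a subsequence converges to a varifold to which Lemma~\ref{boundary-lemma} applies. The convergence is smooth by Allard's theorems. A smooth limit of distinct expanders with the same boundary has a nonzero Jacobi field vanishing on that boundary, which gives the last assertion.
\end{proof}

\section{Big Surfaces and Small Surfaces}\label{big-small-section}

We count the sheets of a varifold near the origin in two ways:
\[
\mu(V)=\frac1{c_0}\int\phi w\,d\|V\|,\qquad
\alpha(V)=\frac1\pi\|V\|(B(0,1)),
\]
where $c_0=\int_{\{z=0\}}\phi w\,d\Hh^2$. We say that $V$ is {\bf small} if both numbers are less than $m-\frac56$, and {\bf big} if both are greater than $m-\frac16$.

The next theorem is a variant of \cite[Theorem 4.3]{HMW}. For us it is essential that $\eps$ not depend on $\lambda$.

\begin{theorem}\label{gap-theorem}
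There is an $\eps=\eps(m)\in(0,\frac14]$ such that the following holds for all $\eps$-flat cones, all $R$ as in \eqref{R-large}, and all $\lambda\ge0$. If $V$ is $\lambda$-critical and is an integral varifold in $\{r<1\}$, then $V$ is either big or small.
\end{theorem}

\begin{proof}
Otherwise there are counterexamples $V_i,\lambda_i$ with $\eps_i\to0$. For each $i$, the smaller of $\mu(V_i)$ and $\alpha(V_i)$ is at most $m-\frac16$, and the larger is at least $m-\frac56$. We get a contradiction by showing that, along a subsequence, they converge to the same integer.

We work in $\{r<4\}$, where $|z|\le5\eps_i$ on $\spt V_i$ by Lemma~\ref{barrier-lemma}. Put
\[
\rho_i=\frac{1+\lambda_i\phi}{1+\lambda_i}\,w,\qquad \sigma_i=\rho_iV_i.
\]
Then $\rho_i\ge\phi w$, and $\rho_i=w$ on $\{r\le1\}$. In particular $\sigma_i\{r\le\frac12\}$ is bounded. Also $\partial_r\log\rho_i\le r/2$ and $\partial_z\log\rho_i=z/2$, and
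\begin{equation}\label{weighted}
\int(\Div_TX+X\cdot\nabla\log\rho_i)\,d\sigma_i=0
\end{equation}
for every $C^1$ field $X$ whose restriction to $\spt V_i$ has compact support in $\{r<4\}$.

We first bound the mass, using a barrier as in \cite{white16}. Let $u=h(r)+z^2$, where $h$ is constant near $0$ and $h=e^{-10r}-e^{-35}$ for $r\ge\frac12$. For large $i$, $u<0$ on $\spt V_i\cap\{3.75\le r<4\}$. For $\frac12\le r\le4$, the eigenvalues of $D^2u$ are
\[
-10e^{-10r}/r\ <\ 100e^{-10r}\ <\ 2,
\]
so $\tr_TD^2u\ge80e^{-10r}$, while $\nabla u\cdot\nabla\log\rho_i\ge-20e^{-10r}$. Thus \eqref{weighted} with $X=(u^+)^2\nabla u$ gives
\[
\int_{1/2\le r<4}60e^{-10r}(u^+)^2\,d\sigma_i\le\text{const}\cdot\sigma_i\{r\le\tfrac12\}.
\]
Hence $\sigma_i\{r\le3\}$ is bounded. Pass to a subsequence so that $\sigma_i\to\sigma$ in $\{r<3\}$. The limit is supported in $\{z=0\}$.

Next we show that $\sigma\{r=2\}=0$. Taking $X=\chi(r)z\,\partial_z$ in \eqref{weighted} and passing to the limit shows that $\sigma$-almost every plane $T$ is horizontal. Taking $X=\chi(r)\partial_r$, with $\chi\ge0$ compactly supported in $(1,3)$, then gives
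\[
-\int\chi'\,d\sigma\le\int\Big(\frac1r+\frac r2\Big)\chi\,d\sigma\le3\int\chi\,d\sigma .
\]
Let $\chi$ rise with bounded slope from $0$ to $1$ and then drop more and more steeply at $r=2$. It follows that $\sigma\{r=2\}=0$.

Finally, we may assume that $\lambda_i$ converges in $[0,\infty]$. On $\{r<2\}$, the $\rho_i$ then converge smoothly to a positive weight. So the $V_i$ converge there to a varifold that is stationary for that weight and is supported in $\{z=0\}$. By the constancy theorem, it is a constant multiple $\theta$ of the disk. By Allard's compactness theorem in $\{r<1\}$, $\theta$ is an integer. Hence $\alpha(V_i)\to\theta$. Since $\phi w\le\rho_i$ and $\sigma\{r=2\}=0$, no part of $\mu(V_i)$ concentrates at $r=2$, so $\mu(V_i)\to\theta$ as well.
\end{proof}

\section{The Main Theorem}\label{main-section}

\begin{theorem}\label{main-theorem}
Let $m\ge3$, let $\eps$ be as in Theorem~\ref{gap-theorem}, and let $C$ be an $m$-sheeted, $\eps$-flat cone. Let $g\ge0$.
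\begin{enumerate}
\item For every $R$ satisfying \eqref{R-large}, the curve $C\cap\partial B(0,R)$ is spanned by a small connected expander of genus $g$ and by a big connected expander of genus $g$.
\item There are connected, properly embedded expanders $E_1$ and $E_2$ of genus $g$, smoothly asymptotic to $C$, with $\alpha(E_1)<m-\frac12<\alpha(E_2)$. They are not congruent.
\end{enumerate}
\end{theorem}

By Theorem~\ref{white-theorem}(2) and Corollary~\ref{compactness-corollary}, it is enough to prove (1) for bumpy $\Gamma$. Indeed, smooth limits preserve the topology, and by Theorem~\ref{gap-theorem} they preserve being big or small. So in Sections~\ref{pinched-section}--\ref{deform-section} we fix $m$, $g$, $R$, and a bumpy $\Gamma$.

\section{Pinched Surfaces}\label{pinched-section}

Let $\Sigma$ be a compact, connected, oriented surface of genus $g$ with $m$ boundary curves, and let
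\[
b=2g+m-1=\dim H_1(\Sigma;\QQ).
\]
Identify $\partial\Sigma$ with $\Gamma$. Number the components $\Gamma_1,\dots,\Gamma_m$ from bottom to top, and give them the boundary orientation. A loop in $\Sigma$ is {\bf essential} if its homology class is nonzero.

For a smooth map $f:\Sigma\to B$, let $K_\delta(f)\subset H_1(\Sigma;\QQ)$ be the span of the loops whose images have diameter less than $\delta$. These subspaces decrease with $\delta$, so for all small $\delta$ they equal one subspace $K(f)$. We say that $f$ is {\bf pinched} if $K(f)\ne0$. Embeddings are not pinched. Two properties are immediate:
\begin{gather}
K(f')\subset K(f)\quad\text{for all $f'$ uniformly close enough to $f$},\label{semicontinuity}\\
K(f)\subset K(\Theta\circ f)\quad\text{for every smooth $\Theta:B\to B$}.\label{irreversible}
\end{gather}

\begin{definition}
A smooth map $f:\Sigma\to B$ is {\bf admissible} if it is the identity on $\partial\Sigma$, is transverse to $\partial B$, satisfies $f^{-1}(\partial B)=\partial\Sigma$, and is either an embedding or pinched. A {\bf family} is a collection of admissible maps $f_a$ that depend continuously, in the smooth topology, on a parameter $a$ in a compact set.
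\end{definition}

We also write $f$ for the varifold $f_\#\Sigma$. It has no atoms, and it depends continuously on the map.

We pinch loops with the following maps. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and $|\chi'|\le2$, and put
\[
k_{p,s,t}(q)=p+\big(1-t\chi(|q-p|/s)\big)(q-p),\qquad0\le t\le1.
\]
This map is $5$-Lipschitz, is the identity outside $B(p,2s)$, and moves points by at most $2s$. It is the identity for $t=0$ and a diffeomorphism for $t<1$. For $t=1$ it collapses $B(p,s)$ to $p$.

Let
\[
\Delta=\Big\{a\in\RR^b:a_i\ge0,\ \sum a_i\le1\Big\},\qquad
\Delta_1=\Big\{a\in\Delta:\sum a_i=1\Big\},
\]
and let
\[
\ell=\sum_{j=1}^m(m-j)\Gamma_j.
\]
The next lemma is the only place where we need $m\ge3$.

\begin{lemma}\label{family-lemma}
There are loops $c_1,\dots,c_b$ forming a basis of $H_1(\Sigma;\QQ)$, and a family $f_a$, $a\in\Delta$, such that
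\begin{enumerate}
\item $c_1+\dots+c_b$ is homologous to $\ell$;
\item $f_a$ is constant on $c_i$ whenever $a_i=0$;
\item $\mu(f_a)<m-1$ for $a\in\Delta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1: one surface.} Let $n=g+1$. Take a small solid torus of revolution $T$ with vertical axis. Give it coordinates $(u,v,\theta)$ with $u^2+v^2\le9$, where $u$ increases downward and $v$ increases away from the axis. In $T$ take the smooth surface
\[
uv=\tfrac1{10}\sin n\theta .
\]
It has four boundary curves, near $u=3$, $v=3$, $u=-3$, and $v=-3$. Cap off the last one with a disk across the hole of $T$. Continue the first three outward as three stacked horizontal sheets, numbered $1,2,3$ from the bottom. Place $m-3$ more horizontal sheets above them. For $3\le j<m$, join sheet $j$ to sheet $j+1$ by a short vertical tube, away from $T$ and from the other tubes. Do all this in $\{r\le4,\ |z|\le1\}$, and then join sheet $j$ to $\Gamma_j$ by disjoint annuli in $\{r\ge4\}$. Call the result $M_0$.

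For $1\le i\le2n$, let $I_i=[(i-1)\pi/n,i\pi/n]$, and let $c_i$ be the loop
\[
M_0\cap T\cap\{\theta\in I_i,\ u=(-1)^{i-1}v\}.
\]
Let $c_{2n+1},\dots,c_b$ be the waists of the tubes. The surface $M_0\cap T$ deformation retracts onto the necklace $c_1\cup\dots\cup c_{2n}$. So its first homology has a basis consisting of these loops and any one of its boundary curves. The cap kills that boundary curve, and each further sheet and tube adds one generator, the waist. Thus the $c_i$ form a basis of $H_1(M_0;\QQ)$. Since $M_0$ is connected and $2n+m-3=b$, we may identify $M_0$ with $\Sigma$.

The $c_i$ with odd $i\le2n$ make up $M_0\cap T\cap\{u=v\}$, and together they separate $\Gamma_1$ from the other boundary curves. Those with even $i\le 2n$ separate $\Gamma_1\cup\Gamma_2$ from the others. The waist between sheets $j$ and $j+1$ separates $\Gamma_1\cup\dots\cup\Gamma_j$ from the others. With suitable orientations, therefore, $\sum c_i$ is homologous to $\sum_{j<m}(\Gamma_1+\dots+\Gamma_j)=\ell$.

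We may arrange that $T$ lies in a ball $B(p_0,s)$, that $c_{2n+j}$ lies in a ball $B(p_j,s)$ for $1\le j\le m-3$, and that the balls $B(p_j,2s)$ have disjoint horizontal projections in $\{r<1\}$. Within the projection of $B(p_j,s)$ there is a small disk $U_j$ over which $M_0$ has exactly $m-2$ sheets. For $j\ge1$ it surrounds the axis of the tube. For $j=0$ it surrounds the axis of $T$ and misses the projection of $T$.

{\bf Step 2: pinching.} Choose smooth functions $\zeta_i:\RR/2\pi\ZZ\to[0,1]$ vanishing exactly on $I_i$. Given $a'\in\RR^{2n}$ with $a_i'\ge0$ and $\sum a_i'=1$, put
\[
e(\theta)=\prod_i\frac{a'_i+\zeta_i(\theta)}2,\qquad
h(\theta)=2\pi\int_0^\theta e\Big/\int_0^{2\pi}e .
\]
Write $\chi$ for $\chi(u^2+v^2)$. Let $D_{a'}$ be the map, supported in $T$, that first multiplies $(u,v)$ by $1-\chi+\chi e(\theta)$ and then replaces $\theta$ by $(1-\chi)\theta+\chi h(\theta)$. It is a diffeomorphism if all the $a'_i$ are positive, and it is constant on $c_i$ if $a_i'=0$.

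For $a\in\Delta$, let $t_0=a_1+\dots+a_{2n}$, let $t_j=a_{2n+j}$ for $j\ge1$, and let $a'=(a_1,\dots,a_{2n})/t_0$. Define $\tilde f_a$ by applying to $M_0$ first $D_{a'}$ and then all the maps $k_{p_j,s,(1-mt_j)^+}$. When $t_0=0$ the whole of $T$ is collapsed, so the result is the same for every $a'$. Hence the $\tilde f_a$ form a family, and it satisfies (2). If $t_j\ge1/m$, then $\tilde f_a$ has exactly $m-2$ sheets over $U_j$.

{\bf Step 3: enlarging the holes.} For $a\in\Delta_1$, some $t_j$ exceeds $1/m$. So there is a partition of unity $\pi_0,\dots,\pi_{m-3}$ on $\Delta$ such that, for $a\in\Delta_1$, $\pi_j(a)>0$ implies $t_j>1/m$. On the plane $\{z=0\}$, let $\omega=c_0^{-1}\phi w\,dx\,dy$, and let $\omega_j$ be a nonnegative $2$-form with integral $1$ supported in $U_j$. For $\tau>0$, Moser's construction \cite{moser} gives diffeomorphisms $H_a$ of the plane, supported in $\{r<3\}$ and continuous in $a$, with
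\[
H_a^*(\omega+\tau\,dx\,dy)=\sum\pi_j(a)\omega_j+\tau\,dx\,dy .
\]
Apply $H_a$ to the horizontal coordinates of $\tilde f_a$. For $a\in\Delta_1$, the integral against $\omega$ of the number of sheets of the resulting map is at most $m-2+O(\tau)$. Fix $\tau$ so that this is less than $m-\frac32$. Now compress the region $\{r\le2\}$ vertically, by a diffeomorphism that is the identity for $r\ge3$. As the compression factor tends to $0$, $\mu$ converges to that integral, uniformly in $a$. This gives (3).
\end{proof}

\begin{lemma}\label{sheets-lemma}
If $f$ is admissible and $\ell\in K(f)$, then $\mu(f)\ge m$.
\end{lemma}

\begin{proof}
Let $\delta>0$. There are at most $b$ loops $\gamma_i$, in general position in the interior of $\Sigma$ and with images of diameter less than $\delta$, such that
\[
n\ell=\sum n_i\gamma_i+\partial Q
\]
for some integers $n\ge1$ and $n_i$ and some integral $2$-chain $Q$. Regard $Q$ as an integer-valued function on $\Sigma\setminus\bigcup\gamma_i$. Near $\Gamma_j$ it equals $n(m-j)$. So the sets $\Sigma_j=\{Q=n(m-j)\}$ are disjoint, and $\partial\Sigma_j$ is $\Gamma_j$ plus a cycle supported in $\bigcup\gamma_i$.

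Compose $f$ with the horizontal projection. The image of that cycle has winding number $0$ about all points outside $b$ disks of radius $b\delta$. The image of $\Gamma_j$ has winding number $\pm1$ about all points of $\{r\le2\}$. So every point of $\{r\le2\}$ outside those disks is covered by each $\Sigma_j$. Since $w(x,y,z)\ge w(x,y,0)$, we get $\mu(f)\ge m-O(\delta^2)$.
\end{proof}

We can now set up the min-max problems. Fix $\Lambda$ larger than the right side of \eqref{area-bound} and larger than $A(f_a)$ for all the maps in Lemma~\ref{family-lemma}. Let $\Psi$ be a smooth nondecreasing function with $\Psi=0$ on $(-\infty,m-\frac23]$ and $\Psi=\Lambda$ on $[m-\frac13,\infty)$. Put
\[
F(V)=A(V)+\Psi(\mu(V)).
\]
By Theorem~\ref{gap-theorem}, $F-A$ is constant near any expander spanning $\Gamma$. Moreover, such an expander is small if $F<\Lambda$ and big if $F>\Lambda$.

\begin{definition}
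Let $P$ be either $\Delta_1$ or $\Delta$. Let $\Pi$ be the set of families $f_a$, $a\in P$, such that
\begin{enumerate}
\item $c_i\in K(f_a)$ whenever $a_i=0$;
\item $F(f_a)<\Lambda$ whenever $a\in\Delta_1$.
\end{enumerate}
For a given family, let $P^*$ be the closure of the set of $a$ for which $f_a$ is an embedding. Let
\[
W=\inf_\Pi\ \max_{a\in P^*}F(f_a).
\]
\end{definition}

By Lemma~\ref{family-lemma}, $\Pi$ is not empty.

\begin{theorem}\label{topology-theorem}
Every family in $\Pi$ contains an embedding. If $P=\Delta_1$, then $W<\Lambda$. If $P=\Delta$, then $W>\Lambda$.
\end{theorem}

\begin{proof}
Identify a linear functional $\beta$ on $H_1(\Sigma;\RR)$ with $(\beta(c_1),\dots,\beta(c_b))\in\RR^b$. Then $\beta(\ell)=\sum\beta_i$. If the $\beta_i$ are linearly independent over $\QQ$, then $\beta$ vanishes on no nonzero rational class.

Take a family in $\Pi$, and let $G=\{a:\mu(f_a)<m\}$. For each $a\in G$, Lemma~\ref{sheets-lemma} gives a functional that vanishes on $K(f_a)$ and equals $1$ on $\ell$. By \eqref{semicontinuity}, it also vanishes on $K(f_{a'})$ for all $a'$ near $a$. A partition of unity now gives a continuous map $\beta:G\to\RR^b$ with
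\[
\beta(a)|_{K(f_a)}=0,\qquad\sum\beta_i(a)=1.
\]
In particular, $\beta_i(a)=0$ whenever $a_i=0$. On $\Delta_1$ we have $F<\Lambda$, so $\mu<m-\frac13$ there, and $\Delta_1\subset G$.

We use the following standard fact. If a continuous map from a simplex to its affine hull sends each facet into the hyperplane of that facet, then its image contains the simplex. (The linear homotopy to the identity keeps the boundary away from the interior points.)

If $P=\Delta_1$, then $\beta$ is such a map. So there is an $a$ for which the $\beta_i(a)$ are linearly independent over $\QQ$. Then $K(f_a)=0$, so $f_a$ is an embedding. That $W<\Lambda$ is clear from the definition of $\Pi$.

If $P=\Delta$, let $\tau$ be a continuous function with $\tau=1$ on $(-\infty,m-\frac13]$ and $\tau=0$ on $[m-\frac14,\infty)$. The map $a\mapsto\tau(\mu(f_a))\beta(a)$, extended by $0$ outside $G$, is again of the type above. So at some $a$ its value is an interior point of $\Delta$ with rationally independent coordinates. Then $f_a$ is an embedding and $0<\tau(\mu(f_a))<1$. Thus $\mu(f_a)>m-\frac13$, and $F(f_a)\ge c_0\mu(f_a)+\Lambda\ge c_0+\Lambda$.
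\end{proof}

\section{Surfaces Near an Expander}\label{near-section}

In this section $S$ is an expander spanning $\Gamma$. It may be disconnected, but each component has nonempty boundary. The first lemma is a version with boundary of the short-loop results in \cite{clw}.

\begin{lemma}\label{loop-lemma}
For each $\delta>0$, the following holds for every connected surface $M$ that spans $\Gamma$ and is close enough to $S$ as a varifold.
\begin{enumerate}
\item $\genus(S)\le\genus(M)$.
\item Either $M$ is homeomorphic to $S$, or $M$ contains a homologically nontrivial loop of diameter less than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth triangulation of $B$, with simplices of diameter less than $\delta$ and transverse to $S$, such that $S$ meets each edge in at most one point, each triangle in at most one arc, and each tetrahedron in at most one disk. (Take a fine triangulation with uniformly nondegenerate simplices, whose vertices stay at a distance from $S$ comparable to the mesh.) Let $G$ be the intersection of $S$ with the $2$-skeleton. Each component of $G$ contains a component of $\Gamma$.

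We claim that, after a small perturbation, the triangulation is transverse to $M$ and each edge meets $M$ exactly as often as it meets $S$. For edges in $\partial B$ this is automatic. Take finitely many vectorfields that are tangent to $\partial B$ and span the tangent spaces of $\partial B$ and of the interior of $B$. Move the triangulation by the time-one flow $\varphi_v$ of a small random linear combination of them, where $v$ has a smooth density. Transversality holds almost surely.

For an edge $e$ not contained in $\partial B$, the map $(v,t)\mapsto\varphi_v(e(t))$ is a submersion. Extend $e$ slightly, and count intersections with a smooth weight that equals $1$ on $e$. By the area and coarea formulas, the expected weighted count is the integral over $M$ of a fixed continuous function of the point and the tangent plane. Therefore
\begin{equation}\label{expected}
\limsup_{M\to S}\ \mathbf E\,\#(M\cap\varphi_ve)\le\#(S\cap e).
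\end{equation}
So, with probability tending to $1$, $M$ misses every edge that misses $S$. In that event, since $M$ meets the boundary of each triangle an even number of times, the parity of $\#(M\cap\varphi_ve)$ is constant along each component of $G$. It is odd along $\Gamma$. Hence $M$ meets every edge that meets $S$. By \eqref{expected}, with probability tending to $1$ it meets each of them exactly once. This proves the claim.

It follows that $M$ meets the $2$-skeleton in a graph $G'$ isomorphic to $G$, together with some loops inside triangles, which we call face loops. Regular neighborhoods of $G'$ in $M$ and of $G$ in $S$ are homeomorphic. Since the latter is $S$ with some disks removed, (1) follows.

Suppose that every loop in $M$ of diameter less than $\delta$ is null-homologous. Call a component of the intersection of $M$ with a tetrahedron a piece. Every piece is planar, because two loops with nonzero intersection number are homologically nontrivial. Every face loop bounds a subsurface of $M$ disjoint from $\partial M$, and hence disjoint from $G'$. That subsurface consists of one piece together with the subsurfaces bounded by the other boundary curves of the piece. By induction, starting from the innermost loops, it is a disk. The boundary of each tetrahedron contains at most one cycle of $G'$. The piece bounded by that cycle, together with the disks bounded by its face loops, is therefore a disk. So $M$ is obtained from $G'$ by attaching disks exactly as $S$ is obtained from $G$.
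\end{proof}

The second lemma is a form of White's minimax property \cite{white94}; see also Marques and Neves \cite{mn}. The proof uses a penalization argument like that of \cite{afm}.

\begin{lemma}\label{minimax-lemma}
Let $q$ be the index of $S$. There are a constant $c>0$ and a smooth family of diffeomorphisms $\psi_v$ of $B$, $v\in\RR^q$, fixing $\partial B$ pointwise and with $\psi_0$ the identity, that have the following property. If $v_0>0$ is small and $V$ is close enough to $S$, then the function
\[
A_V(v)=A(\psi_{v\#}V),\qquad|v|\le v_0,
\]
satisfies $D^2A_V\le-c$ and has its maximum at an interior point $v(V)$, which depends continuously on $V$. If also $V$ is a limit of surfaces spanning $\Gamma$, then
\begin{equation}\label{minimax}
\max A_V\ge A(S).
\end{equation}
\end{lemma}

\begin{proof}
We work in the metric $w\,\delta_{ij}$. The surface $S$ divides $B$ into two open sets, not necessarily connected. Let $\varsigma=\pm1$ on them, and let $\nu$ be the unit normal pointing into $\{\varsigma=1\}$. Let $\varphi_1,\dots,\varphi_q$ be orthonormal Dirichlet eigenfunctions for the negative eigenvalues of the second variation. Extend $\varphi_i\nu$ to a vectorfield $X_i$ vanishing on $\partial B$, and let $\psi_v$ be the time-one flow of $\sum v_iX_i$. Then $A_S$ has a nondegenerate maximum at $0$, and $A_V\to A_S$ in $C^2$ as $V\to S$. This gives everything except \eqref{minimax}, which it suffices to prove for surfaces.

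Consider mod $2$ chains $T=S+\partial Q_T$, where $Q_T\subset B$ is a set of finite perimeter. Extend the $\varphi_i$ smoothly to $B$, and put
\[
I(T)=\Big(\int_{Q_T}\varsigma\varphi_i\Big)_{i=1}^q .
\]
Suppose that surfaces $M_j$ spanning $\Gamma$ converge to $S$ and violate \eqref{minimax}. Any limit of the $M_j$ as mod $2$ chains is supported in $S$ and has boundary $\Gamma$, so it is $S$. Thus the volumes $|Q_{M_j}|$ tend to $0$, and $I(\psi_vM_j)\to I(\psi_vS)$ uniformly in $v$. The derivative of $v\mapsto I(\psi_vS)$ at $0$ is the identity. By a degree argument there are $v_j\to0$ with $I(\psi_{v_j}M_j)=0$. Replacing $M_j$ by $\psi_{v_j}M_j$, we may assume that
\[
I(M_j)=0,\qquad A(M_j)<A(S),\qquad q_j:=|Q_{M_j}|\to0 .
\]

Extend $\nu$ to a smooth field of length at most $1$. The divergence theorem gives a constant $N_0$ with $A(S)\le A(T)+N_0|Q_T|$ for all $T$. Since $\Gamma$ is bumpy, there is an $N_1$ such that the form
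\begin{equation}\label{coercive}
\tfrac12\delta^2A(u,u)+N_1\sum_i\Big(\int_Su\varphi_i\Big)^2
\end{equation}
is coercive on $H^1_0(S)$. Let $T_j$ minimize
\[
J_j(T)=A(T)+N_1|I(T)|^2+2N_0(|Q_T|-q_j)^+ .
\]
Then $J_j(T_j)\le J_j(M_j)<A(S)$, which forces $|Q_{T_j}|\le2q_j$ and $A(T_j)<A(S)$. By lower semicontinuity $A(T_j)\to A(S)$, so $T_j\to S$ as varifolds.

Nearest point projection onto $B$ does not increase $A$. Hence $A(T_j)\le A(T_j+\partial Q)+\text{const}\cdot|Q|$ for every set $Q$ of finite perimeter in a fixed neighborhood of $B$. So the $T_j$ have uniformly bounded mean curvature in $\RR^3\setminus\Gamma$. By Allard's interior and boundary regularity theorems, $T_j$ is the normal graph over $S$ of a function $u_j$ that vanishes on $\Gamma$, and $u_j\to0$ in $C^1$. But then $J_j(T_j)-A(S)$ is at least the value of \eqref{coercive} at $u_j$ minus $o(\|u_j\|^2_{H^1})$. This is nonnegative for large $j$, a contradiction.
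\end{proof}

\section{Deforming Families}\label{deform-section}

Fix one of the two choices of $P$, and put $\Lambda'=|W-\Lambda|$, which is positive by Theorem~\ref{topology-theorem}. All our deformations replace a family $f_a$ by a family $f_a'=\Theta_a\circ f_a$. By \eqref{irreversible}, a pinched map stays pinched, so $P^*$ can only shrink. The new family is again in $\Pi$ provided that
\begin{equation}\label{stay}
F(f_a)>W-\Lambda'\quad\text{and}\quad F(f'_a)<W+\Lambda'\qquad\text{whenever $f_a'\ne f_a$}.
\end{equation}
Indeed, if $W<\Lambda$, then the second inequality says that $F(f_a')<\Lambda$. If $W>\Lambda$, then the first shows that nothing is changed on $\Delta_1$.

The first variation of $F$ at $V$ is the first integral in \eqref{critical}, with
\[
\lambda=\lambda(V):=\Psi'(\mu(V))/c_0\ge0.
\]
Let $\Cc$ be the compact set of varifolds $V$ that are $\lambda(V)$-critical and have $F(V)=W$. Let $\Ss$ be the set of expanders that span $\Gamma$, have genus at most $g$, and have $F=W$. By Corollary~\ref{compactness-corollary}, $\Ss$ is finite.

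We first describe how to push a family inward while keeping its boundary fixed. Let $X$ be strictly inward, with flow $\varphi_t$. For a varifold $V$, let $V^t$ be the sum of $\varphi_{t\#}V$ and the strip swept out by $\Gamma$ up to time $t$. Let $\sigma_s(p)=1-\chi(2(R-|p|)/s)$. This vanishes near $\partial B$ and equals $1$ outside a collar of width $s$. Put
\begin{equation}\label{push}
\Theta(p)=\varphi_{t\sigma_s(p)}(p).
\end{equation}
For small $s$ we have $X\cdot\nabla\sigma_s\ge0$, so $\Theta$ has positive Jacobian. It is therefore a diffeomorphism of $B$, and it fixes $\partial B$. The maps in a family are uniformly transverse to $\partial B$. Hence, as $s\to0$, the varifolds $\Theta\circ f_a$ converge to $(f_a)^t$, uniformly in $a$. The same holds if $t\ge0$ depends continuously on $a$, or if $X$ is a nonnegative combination of finitely many strictly inward fields with coefficients continuous in $a$.

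\begin{lemma}[Tightening]\label{tight-lemma}
For each neighborhood $\Uu$ of $\Cc$ there is an $\eta_1>0$ with the following property. For every $\eta>0$ there is a family in $\Pi$ such that $F(f_a)<W+\eta$ on $P^*$, and such that $f_a\in\Uu$ whenever $a\in P^*$ and $F(f_a)\ge W-\eta_1$.
\end{lemma}

\begin{proof}
Let $\Uu'$ be an open neighborhood of $\Cc$ whose closure lies in $\Uu$. Let $G(V,X)$ be the left side of \eqref{critical} with $\lambda=\lambda(V)$. It is continuous in $V$, and convex and positively homogeneous in $X$. For each $V$ in the compact set $\{F=W\}\setminus\Uu'$, there is a strictly inward $X$ with $G(V,X)<0$.

Hence there are $\gamma,\eta_2>0$, finitely many strictly inward fields $X_i$, and continuous functions $\pi_i(V)\ge0$ with the following properties. On the support of $\pi_i$ we have $G(V,X_i)\le-2\gamma$ and $|F-W|\le\Lambda'/2$. On $\{|F-W|\le\eta_2\}\setminus\Uu'$ we have $\sum\pi_i=1$. Define $V^t$ using the field $\sum\pi_i(V)X_i$. Fix $t>0$ so small that
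\[
F(V^t)\le F(V)-\gamma t\sum\pi_i(V)
\]
for all $V$, and so that $V^t\in\Uu$ whenever $V\in\overline{\Uu'}$.

Now take a family in $\Pi$ whose maximum on $P^*$ is very close to $W$, and apply \eqref{push} with $s$ very small. Then \eqref{stay} holds, and the new family has the asserted properties with $\eta_1=\frac12\min\{\eta_2,\gamma t\}$.
\end{proof}

Let $n=2b+4$ and $L=2^bn+1$. A {\bf chain} is a set of $L$ concentric annuli, with closures in the interior of $B$, in which the inner radius of each annulus exceeds three times the outer radius of the preceding one. The next lemma is the combinatorial argument of Almgren and Pitts \cite{pitts}, with pinching allowed as an additional move.

\begin{lemma}[Patching]\label{patch-lemma}
There is a $c_1=c_1(b,R)$ with the following property. Let $f_a$, $a\in P$, be a family. Let $Y\subset P$ be compact, let $O\supset Y$ be open, and let $\delta,\eta>0$. Let $\omega$ be the supremum, over $a\in O$, of the weighted area of $f_a$ in a ball of radius $c_1\delta$. Suppose that each $y\in Y$ satisfies one of the following:
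\begin{enumerate}
\item[(a)] $f_y$ maps some essential loop into a ball $B(p,\delta)$ with $B(p,c_1\delta)\subset B$.
\item[(b)] $f_y$ is an embedding, and there is a chain of annuli, with outer radii greater than $c_1\delta$, in none of which it is $\eta$-a.m.
\end{enumerate}
Then there is a family $f'_a=k_a\circ\psi_a\circ f_a$, equal to $f_a$ for $a\notin O$, such that:
\begin{enumerate}
\item $\psi_a$ is a diffeomorphism supported in at most $n$ disjoint annuli. They come from the chains of points $y$ that we may take as close to $a$ as we like. In each annulus, $\psi_a$ increases $A$ by at most $\eta/4$.
\item If $a\in Y$ and $f_a'$ is an embedding, then $A(\psi_a\circ f_a)\le A(f_a)-2\eta$.
\item $k_a$ is supported in a set disjoint from those annuli, in which the weighted area is at most $c_1\omega$ both before and after $k_a$ is applied.
\item If (a) holds for every $y\in Y$, then we may take $\psi_a$ to be the identity, and $f'_a$ is pinched for every $a\in Y$.
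\end{enumerate}
\end{lemma}

\begin{proof}
Each $y\in Y$ has a small neighborhood in $O$ on which its data can be used. In case (a), the same loop and ball work throughout the neighborhood. In case (b), for all $a$ in the neighborhood, each of the $L$ isotopies raises $A(f_a)$ by at most $\eta/4$ at all times and has lowered it by at least $\eta/2$ at time $1$.

For $1\le i\le n$, consider the grid of open cubes in $\RR^b$ with vertices $h(\ZZ^b+\frac in(1,\dots,1))$. Keep only the cubes that meet $Y$. For small $h$, each of them (intersected with $P$) lies in one of the neighborhoods above, and so acquires a type, (a) or (b), and the corresponding data. Let $t_Q:P\to[0,1]$ be continuous, equal to $0$ outside the cube $Q$, and equal to $1$ at points of $Q$ at distance at least $h/4n$ from $\partial Q$. Each coordinate of a point is within $h/4n$ of the walls of at most one grid. So each $a$ has $0<t_Q(a)<1$ for at most $b$ cubes, and each $a\in Y$ has $t_Q(a)=1$ for at least $n-b=b+4$ cubes. Each cube meets fewer than $L$ others.

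To a cube $Q$ of type (a) in the $i$th grid, with ball $B(p,\delta)$, assign the maps $k_{p,10^i\delta,t_Q(a)}$. They are supported in $B(p,2\cdot10^i\delta)$. We take $c_1>2\cdot10^n$.

To each cube of type (b) we assign one annulus from its chain, disjoint from the balls and annuli assigned to all the cubes that it meets. Note that a set of diameter at most twice the smallest outer radius in a chain meets at most one annulus of that chain. So first discard from each chain the annuli that meet the ball of a neighboring cube. Then, among all remaining annuli of cubes not yet served, choose one of least outer radius. Assign it to its cube, discard from the neighboring chains the annuli that meet it, and repeat. A chain loses at most one annulus for each neighbor, so it is never exhausted.

Let $\psi_a$ be the composition of the chosen isotopies, each run up to time $t_Q(a)$. Let $k_a$ be the composition of the collapsing maps, in order of increasing $i$. Then (1) holds. Since $k_a$ is $5^n$-Lipschitz and is supported in at most $n$ of the balls, (3) holds for a suitable $c_1$.

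Suppose $t_Q(a)=1$ for a cube $Q$ of type (a) in the $i$th grid. The diffeomorphism $\psi_a$ does not move the loop belonging to $Q$, and the earlier collapses move it by at most $\frac29\cdot10^i\delta$. So it is still in $B(p,10^i\delta)$ when that ball is collapsed, and $f_a'$ is pinched. If there is no such cube, then $k_a\circ\psi_a$ is a diffeomorphism. In either case $f'_a$ is admissible. This also proves (4).

Finally, if $a\in Y$ and $f'_a$ is an embedding, then all the cubes with $t_Q(a)=1$ have type (b). So $\psi_a$ changes $A$ by at most $-(b+4)\eta/2+b\eta/4\le-2\eta$.
\end{proof}

Fix $s_0>0$. We say that an annulus is {\bf allowed} for a surface $M$ if its outer radius is at most $s_0$ and if, in case $|\mu(M)-(m-\frac12)|\le\frac14$, it lies in $\{r<1\}$. The reason for the last condition is that an isotopy supported in $\{r<1\}$ changes $A$ and $\mu$ in the same direction.

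\begin{lemma}\label{regularity-lemma}
Let $M_j$ be admissible embeddings that converge to $V\in\Cc$, and let $\eta_j\to0$. Suppose that $M_j$ is $\eta_j$-a.m.\ in at least one annulus of every chain of allowed annuli. Then $V\in\Ss$.
\end{lemma}

\begin{proof}
Let $p$ be an interior point of $B$ with $r<1$. We claim that there are an $s>0$ and a subsequence such that, in each annulus with center $p$ and outer radius less than $s$, $M_j$ is $\eta_j$-a.m.\ for all large $j$. If not, we could choose $L$ smaller and smaller annuli, passing each time to a subsequence that is not almost minimizing in the new annulus. That would contradict the hypothesis.

Every small enough annulus centered at another point of $B(p,s)$ lies in one of those annuli. Also, $V$ is stationary for $A$ in the interior of $B\cap\{r<1\}$, where $\phi$ is constant. By Theorem~\ref{ss-theorem}, $V$ is smooth near $p$, with integer multiplicity. Hence Theorem~\ref{gap-theorem} applies, and $|\mu(V)-(m-\frac12)|>\frac13$.

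It follows that $\lambda(V)=0$, and that for large $j$ all annuli of outer radius at most $s_0$ are allowed. The argument above now applies at every interior point of $B$. By Lemma~\ref{boundary-lemma}, $V$ is an expander spanning $\Gamma$, and by Lemma~\ref{loop-lemma}(1) its genus is at most $g$.
\end{proof}

\begin{proposition}\label{lower-proposition}
For each $\kappa>0$ there is a family in $\Pi$ such that $F(f_a)<W$ for all $a\in P^*$ with $\dist(f_a,\Ss)\ge\kappa$.
\end{proposition}

\begin{proof}
The set $\Cc$ is compact, and its members have no atoms (Lemma~\ref{barrier-lemma}). So by choosing $s_0$ and an open neighborhood $\Uu$ of $\Cc$ small, we can make the area of every member of $\Uu$ in every ball of radius $s_0$ as small as we like. We do this so that, for small $\eta$ and $\omega$, the maps of Lemma~\ref{patch-lemma} with annuli of outer radius at most $s_0$ move members of $\Uu$ by less than $\kappa/4$ and change $\mu$ by less than $1/30$. We also require that $|F-W|<\Lambda'/2$ on $\Uu$.

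By Lemma~\ref{regularity-lemma}, after shrinking $\Uu$, the following holds for all sufficiently small $\eta$. Every admissible embedding in $\Uu$ at distance at least $\kappa/4$ from $\Ss$ has a chain of allowed annuli in none of which it is $\eta$-a.m.

Let $\eta_1$ be given by Lemma~\ref{tight-lemma}. Choose $\eta$ much smaller than $\eta_1$ and $\Lambda'$, and take a family from that lemma with $F<W+\eta/2$ on $P^*$. Put
\[
Y=\{a\in P^*:F(f_a)\ge W-\eta_1,\ \dist(f_a,\Ss)\ge\kappa/4\},\qquad O=\{a:f_a\in\Uu\}.
\]
Now choose $\delta$ very small. The maps $f_a$ have no atoms and form a compact set, so $\omega\to0$ as $\delta\to0$. They are also uniformly embedded near $\partial B$, so essential loops with small images stay a definite distance from $\partial B$. Thus every pinched $y\in Y$ satisfies (a) of Lemma~\ref{patch-lemma}. Every other $y\in Y$ satisfies (b): an annulus in which $f_y$ is not $\eta$-a.m.\ contains weighted area at least $\eta>\omega$, so its outer radius exceeds $c_1\delta$. Let $f'_a$ be the resulting family.

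Let $D$ be the change in $A$ caused by $\psi_a$. If $|\mu(f_a)-(m-\frac12)|\le\frac15$, then the annuli used at $a$ lie in $\{r<1\}$, so $\mu$ changes by $D/c_0$. Since $\Psi$ is nondecreasing and Lipschitz, $F$ changes by at most $D$ if $D\le0$, and by $O(D)$ otherwise. If $|\mu(f_a)-(m-\frac12)|>\frac15$, then $\Psi$ is constant within $1/30$ of $\mu(f_a)$, so $F$ changes by exactly $D$. For small $\delta$, the map $k_a$ changes $F$ by less than $\eta$. Thus
\[
F(f_a')\le F(f_a)+O(\eta)\quad\text{for all $a$},
\]
which gives \eqref{stay}, and
\[
F(f'_a)\le F(f_a)-\eta\quad\text{if $a\in Y$ and $f_a'$ is an embedding}.
\]
Consequently, every embedding $f'_a$ either has $F(f_a')\le W-\eta/2$ or is within $\kappa/2$ of $\Ss$. The same alternative holds on the closure of the set of such $a$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof-section}

\begin{theorem}\label{existence-theorem}
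For each of the two choices of $P$, the set $\Ss$ contains a connected expander of genus $g$.
\end{theorem}

\begin{proof}
Suppose not. We will construct a family in $\Pi$ with $\max_{P^*}F<W$, which is impossible. We start with a family given by Proposition~\ref{lower-proposition}, for a small $\kappa$ to be chosen, and we modify it near each $S\in\Ss$. Since $\Ss$ is finite, these modifications do not interfere with each other, so we describe just one. Throughout, $P^*$ and
\[
d(a)=\dist(f_a,S)
\]
refer to the starting family.

Take $\psi_v$, $c$, and $v_0$ from Lemma~\ref{minimax-lemma}. We choose $v_0$ so small that $F-A$ is constant near all the surfaces $\psi_vS$, $|v|\le v_0$, and so that
\[
\eta_0:=cv_0^2/4<\Lambda'/2.
\]
Note that $\eta_0$ does not depend on $\kappa$.

{\bf Step 1: pushing down.} If $a\in P^*$ and $\kappa\le d(a)\le5\kappa$, then $F(f_a)<W=F(S)$, so $A(f_a)<A(S)$. By \eqref{minimax}, $v(f_a)\ne0$. (If $S$ has index $0$, this means that there are no such $a$.) Put $e_a=-v(f_a)/|v(f_a)|$. By concavity,
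\[
A(\psi_{te_a}\circ f_a)\le A(f_a)-ct^2/2\qquad(0\le t\le v_0).
\]
Let $t:\RR\to[0,v_0]$ be continuous, equal to $v_0$ on $[2\kappa,4\kappa]$ and to $0$ outside $(\kappa,5\kappa)$. Put $v_a=t(d(a))e_a$ for $a\in P^*$. Extend $v_a$ continuously to $P$, with $|v_a|\le v_0$ and with $v_a=0$ where $d\ge6\kappa$. Replace $f_a$ by $\psi_{v_a}\circ f_a$. This does not increase $F$ anywhere on $P^*$, and now
\begin{equation}\label{margin}
F\le W-2\eta_0\quad\text{on }P^*\cap\{2\kappa\le d\le4\kappa\}.
\end{equation}

Let $Y=P^*\cap\{d\le3\kappa\}$. Since $S$ is not homeomorphic to $\Sigma$, Lemma~\ref{loop-lemma} shows that for each $a\in Y$ there is an essential loop whose image has diameter less than $\delta$, where $\delta=\delta(\kappa)\to0$ as $\kappa\to0$. (For pinched maps this is true by definition, and the $\psi_v$ are uniformly Lipschitz.) By compactness, finitely many loops in the interior of $\Sigma$ serve for all of $Y$.

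{\bf Step 2: moving the loops away from $\partial B$.} Apply \eqref{push} with $X=-p$. We use a time that equals $\tau$ where $d\le3.5\kappa$ and decreases to $0$ at $d=4\kappa$. Choose $\tau>0$, independently of $\kappa$, so small that this increases $F$ by less than $\eta_0/2$ whenever the collar is thin enough. Take the collar so thin that it also misses the images of the chosen loops. Those images are then simply dilated by $e^{-\tau}$, so they lie at distance at least $(1-e^{-\tau})R$ from $\partial B$.

{\bf Step 3: pinching.} If $\kappa$ is small, then (a) of Lemma~\ref{patch-lemma} now holds at every point of $Y$. Apply that lemma with $O=\{d<3.5\kappa\}$. As $\kappa$ and the width of the collar tend to $0$, the varifolds with $a\in O$ approach the compact set
\[
\{(\psi_vS)^\tau:|v|\le v_0\},
\]
whose members have no atoms. Hence $\omega\to0$. We fix $\kappa$ so small that this step increases $F$ by less than $\eta_0/2$.

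The final family is in $\Pi$. Indeed, we changed $f_a$ only where $d(a)<6\kappa$. There $F$ was $W+o(1)$ as $\kappa\to0$, and it is now at most $W+\eta_0+o(1)$, so \eqref{stay} holds.

All the maps with $a\in Y$ are now pinched. So the parameters of the embeddings lie in the compact set of $a\in P^*$ for which $d(a)\ge3\kappa$ for every $S\in\Ss$. Where $3\kappa\le d\le4\kappa$, we have $F\le W-\eta_0$ by \eqref{margin}. On the rest of that compact set $F$ has not increased, so $F<W$ by Proposition~\ref{lower-proposition}. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
By Theorem~\ref{topology-theorem}, the expander given by Theorem~\ref{existence-theorem} has $F<\Lambda$ if $P=\Delta_1$, and $F>\Lambda$ if $P=\Delta$. So it is small in the first case and big in the second. This proves (1) for bumpy $\Gamma$, and hence in general, as explained in Section~\ref{main-section}.

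Now let $R\to\infty$. By Theorem~\ref{escape-theorem}, subsequences of the small and of the big expanders converge smoothly to expanders $E_1$ and $E_2$ that are smoothly asymptotic to $C$. By the same theorem, $|p|$ has no critical points on any of these surfaces outside $B(0,\tilde R)$. So each surface has the topology of its intersection with $B(0,\tilde R+1)$, and the limits are connected and have genus $g$. Moreover, $\alpha(E_1)\le m-\frac56$ and $\alpha(E_2)\ge m-\frac16$.

In particular, no element of $O(3)$ carries $E_1$ to $E_2$. If some other isometry did, then a nontrivial translate of $E_2$ would be an expander. The translation vector would then be tangent to $E_2$ everywhere, by the expander equation $H=p^\perp/2$. So $C$ would be invariant under a line of translations, which is impossible for an $m$-sheeted cone with $m\ge3$.
\end{proof}

Theorem~\ref{intro-theorem} follows from part (2).

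\section{The Genus After a Singularity}\label{ilmanen-section}

For every large $k$, Hoffman, Mart\'in, and White \cite{HMW-shrinkers} constructed a connected shrinker $M_k$ of genus $2k-2$ that is smoothly asymptotic to a $3$-sheeted, $\eps_k$-flat cone $C_k$, where $\eps_k\to0$. See \cite[Theorem 1.1]{HMW}.

\begin{theorem}\label{flow-theorem}
Let $k$ be sufficiently large.
\begin{enumerate}
\item For every $g\ge0$, the flow $|t|^{1/2}M_k$, $t<0$, has at least two non-congruent self-similar continuations that are smooth, connected, and of genus $g$ for all $t>0$.
\item There is a mean curvature flow of closed surfaces in $\RR^3$, defined for $-1\le t<0$, with the following property. For every integer $j\ge2-2k$, it can be continued past $t=0$ as an integral Brakke flow that is smooth except at the spacetime origin and whose genus changes there by exactly $j$.
\end{enumerate}
\end{theorem}

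\begin{proof}
Choose $k$ with $\eps_k<\eps(3)$. For (1), continue the flow by $C_k$ at $t=0$ and by $t^{1/2}E$ for $t>0$, where $E$ is either of the expanders of genus $g$ in Theorem~\ref{main-theorem}(2).

For (2), we use J.~Chen's theorem \cite[Theorem 1.2]{jchen}. It associates to each connected, nonflat, asymptotically conical shrinker $M$ a flow of closed surfaces on $[-1,0)$ with the following property. For each connected, properly embedded expander $E$ smoothly asymptotic to the cone of $M$, the flow extends for a short time as an integral Brakke flow that is smooth except at the spacetime origin, and its genus changes there by $\genus(E)-\genus(M)$. Take $M=M_k$, and take $E$ of genus $j+2k-2$.
\end{proof}

\end{document}
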